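\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}{\operatorname{av}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title[Absolutely Continuous Spectrum at a Power Rate]{Absolutely Continuous Spectrum of Multidimensional Limit-Periodic Schr\"odinger Operators with a Power Rate of Approximation.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $H=-\Delta+V(x)$ in dimension $d\geq 2$, where $V$ is limit-periodic and is approximated by periodic potentials only at a power rate. We prove that, for almost every such potential, the spectrum contains a semiaxis and is purely absolutely continuous on it. For weak potentials the whole spectrum is purely absolutely continuous with probability close to one.
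\end{abstract}

\maketitle

\section{Main Results.}

The subject of this paper is the operator
\begin{equation}\label{H}
H=-\Delta+V(x),\qquad V(x)=\sum_b v_be^{i\langle b,x\rangle},
\end{equation}
in $L_2(\R^d)$, $d\ge2$, with a limit-periodic potential of the following kind. Let $\Gamma$ be a lattice in $\R^d$ and $\Gamma^\dagger$ its dual lattice. Fix $0<\theta\le1/2$ and integers $2\le L_1<L_2<\dots$, each dividing the next, such that
\begin{equation}\label{L}
L_n^{1+\theta}\le L_{n+1}\le L_n^{1/\theta}.
\end{equation}
The main example is $L_n=2^{2^n}$. The frequencies $b$ run over the union of the sets
$$\Theta_n=\{b\in L_n^{-1}\Gamma^\dagger:\ |b|\le L_n\}.$$
Let $h(b)$ be the smallest $L_n$ with $b\in\Theta_n$. We assume that
\begin{equation}\label{V}
v_0=0,\qquad v_{-b}=\overline{v_b},\qquad |v_b|\le C_0h(b)^{-A}.
\end{equation}
For instance, let $V=\sum_rV_r$ have mean zero, where $V_r$ has the period lattice $2^r\Gamma$ and $\|V_r\|_{C^s}\le C2^{-sr}$ with an integer $s\ge2A$. Then \eqref{V} holds with $L_n=2^{2^n}$.

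We call $V$ \emph{random} if \eqref{V} holds and the numbers $\Re v_b$, $\Im v_b$, taken for one $b$ from each pair $\pm b\ne0$, are independent and have probability densities bounded by $C_0h(b)^{A+1}$. An example is $v_b=v_b^0+h(b)^{-A-1}\xi_b$, where $v^0_b$ is any sequence obeying \eqref{V} and $\xi_b$ are independent and uniformly distributed in the unit square. A property that holds almost surely for all random $V$ is therefore prevalent, in the sense of \cite{HSY}, in the Banach space of potentials defined by \eqref{V}.

In dimension one, rapidly approximated limit-periodic potentials have purely absolutely continuous spectrum, which is generically a Cantor set \cite{AS,PT}. For $d\ge2$ one expects no gaps at high energies, as in the Bethe--Sommerfeld conjecture for periodic operators \cite{DT,Pa}. Skriganov and Sobolev \cite{SS} proved this for $d\le4$ and limit-periodic potentials that are periodic in one direction. Karpeshina and Lee proved, for $d=2$, that the absolutely continuous spectrum contains a semiaxis, first for $(-\Delta)^l+V$ with $l\ge6$ \cite{KL1,KL2} and then for $l=1$ \cite{KL3}. They assume $\|V_r\|_\infty\le C\exp(-2^{\eta r})$, and they point out that this decay is essential for their procedure. Kr\"uger \cite{Kr} proved pure absolute continuity on $\Z^d$, again under superexponential approximation. Karpeshina, Parnovski and Shterenberg \cite{KPS} obtained a semiaxis of absolutely continuous spectrum in every dimension $d\ge2$ for quasi-periodic trigonometric polynomials with almost every choice of frequencies. Some condition on the rate is needed, since there are multidimensional limit-periodic operators whose spectrum has measure zero \cite{DFG}.

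We show that a power rate suffices for typical potentials, in every dimension $d\geq2$, and that singular spectrum is absent at high energies. Let $D(\lambda)$ be the integrated density of states of $H$.

\begin{Thm}\label{T1}
There are $A_0$ and $\alpha>0$, depending only on $d$ and $\theta$, with the following property. If $A\ge A_0$ and $V$ is random, then almost surely there is $\lambda_*$ such that:
\begin{enumerate}
\item the spectrum of $H$ contains $[\lambda_*,\infty)$;
\item the spectrum of $H$ is purely absolutely continuous on $[\lambda_*,\infty)$;
\item for $\lambda\ge\lambda_*$ and $0<\eta\le1/4$, with $c=c(d)>0$,
\begin{equation}\label{IDS}
c\lambda^{d/2-1}\eta\le D(\lambda+\eta)-D(\lambda)\le\lambda^d\eta^\alpha .
\end{equation}
\end{enumerate}
\end{Thm}

\begin{Thm}\label{T2}
Let $A\ge A_0$ and let $V$ be random. For all sufficiently small $\kappa>0$, with probability at least $1-2\kappa$, the whole spectrum of $-\Delta+\kappa V$ is purely absolutely continuous.
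\end{Thm}

As in \cite{KL1,KL2,KL3}, we approximate $H$ by periodic operators with growing periods. There, and in \cite{Kr}, resonances are controlled through analytic functions whose number of zeros is a power of the period. This produces exponentially small denominators. We replace that estimate by two arguments which lose only powers of the period.

The first argument gives the upper bound in \eqref{IDS}. If this bound fails, then a periodic operator has a small, almost flat piece of a band. A random potential destroys such a piece unless the modulus of the Bloch function is almost independent of the quasimomentum. We prove that in the latter case there is an almost flat band over the \emph{whole} dual cell (Lemma \ref{L:flat}). This is ruled out by an estimate obtained at an earlier step. Randomness is used only in this argument.

The second argument gives the lower bound. We attach to the eigenvalue counting function a signed area of the concave part of the isoenergetic surface. This quantity does not change when the period is multiplied, and it changes very little when the next part of the potential is added. No resonant sheets have to be located. Absolute continuity is also deduced from the upper bound alone.

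Several tools come from earlier work. Counting functions were applied to the Bethe--Sommerfeld problem in \cite{DT}, and to limit-periodic operators in \cite{SS}. The block decomposition in our first step is of the kind used in \cite{Pa}, and for periodic operators the lower bound in \eqref{IDS} is proved in \cite{MPP}. Lemma \ref{L:geom} is Bourgain's separation lemma \cite{B1}; see \cite{BM} for general lattices. Semi-algebraic estimates are standard in localization theory \cite{B2}. Variation of the potential is the usual way to remove degeneracies of band functions; see \cite{KR}, and \cite{TY} for the generic nondegeneracy of band edges.

We do not prove Theorem \ref{T1} for every potential obeying \eqref{V}, and we do not construct eigenfunctions close to plane waves. The number $\theta$ may be arbitrarily small, but the proof needs $\theta>0$: the randomness at one scale has to dominate all later scales. We have not optimized $A_0$.

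Section 2 contains the recurrent procedure, which gives the upper bound in \eqref{IDS}. The lower bound is proved in Section 3, and absolute continuity in Section 4.

\section{Recurrent Procedure.}

Constants $C,c$ which appear in exponents depend only on $d$ and $\theta$, and \emph{never on $A$}. We take $A$ large in terms of these constants. Other constants, and the meaning of ``large $n$'' or ``large $\rho$'', may also depend on $A$, $\Gamma$, $C_0$ and the sequence $L_n$. Lebesgue measure is denoted by $|\cdot|$.

\subsection{Periodic Operators.}
Let $V^{(n)}$ be the sum in \eqref{H} over $b\in\Theta_n$, and let $H^{(n)}=-\Delta+V^{(n)}$. Since $\#\Theta_n\le CL_n^{2d}$, there is $C_1\ge1$ such that, for large $n$,
$$\sum_b|v_b|\le C_1,\qquad \sum_{b\notin\Theta_n}|v_b|\le\epsilon_n:=L_{n+1}^{-A+2d+1}.$$
Let $K$ be the half-open parallelepiped spanned by a basis of $\Gamma^\dagger$, and let $K_n=L_n^{-1}K$. The Bloch operators
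$$H^{(n)}(k)=(-i\nabla+k)^2+V^{(n)},\qquad k\in K_n,$$
act on $L_n\Gamma$-periodic functions with the norm $(\av|\psi|^2)^{1/2}$, where $\av$ is the mean over a cell. We identify such a function with the sequence of its Fourier coefficients in $l_2(L_n^{-1}\Gamma^\dagger)$.

Let $N_n(E,k)$ be the number of eigenvalues of $H^{(n)}(k)$ below $E$, and put $D_n(E)=(2\pi)^{-d}\int_{K_n}N_n(E,k)dk$. If $m>n$, then $K_n$ is a disjoint union of translates $K_m+b$, $b\in P_{n,m}$. Regarding $V^{(n)}$ as $L_m\Gamma$-periodic, we get
\begin{equation}\label{fold}
\sum_{b\in P_{n,m}}N_n(E-\epsilon_n,k+b)\le N_m(E,k)\le\sum_{b\in P_{n,m}}N_n(E+\epsilon_n,k+b).
\end{equation}
We normalize the integrated density of states by $D=\liminf D_n$. It is constant on each gap of $H$, and $D_n(E-\epsilon_n)\le D(E)\le D_n(E+\epsilon_n)$. Put
$$\omega(E,\eta)=D(E+\eta)-D(E-\eta).$$

Let $M_n=L_n^{1/(\sigma\theta)}$, where $\sigma=\sigma(d)\in(0,1)$ is chosen in Section \ref{S:first}. Let $\hat H_n(k)$ be the restriction of the matrix $H^{(n)}(k)$ to the indices $|b|\le M_n^3$. Its size is at most $L_n^C$. We denote its eigenvalues, in increasing order, by $\lambda_j(k)$, and the projection onto the whole eigenspace of $\lambda_j(k)$ by $P_j(k)$. The counting function of $\hat H_n(k)$ is $\hat N_n$, and $\hat D_n$ is defined from $\hat N_n$ as above. Let $\Pi_r$ be the projection onto the indices $|b|>r$.

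\begin{Lem}\label{L:trunc}
Let $n$ be large and $|z|\le2M_n^3$. Suppose that $(H^{(n)}(k)-z)u$ or $(\hat H_n(k)-z)u$ is supported in $|b|\le M_n^2$. Then $\|\Pi_{M_n^3-L_n}u\|\le e^{-2M_n}\|u\|$. Moreover, for $E\le M_n^3$,
\begin{gather}
N_n(E-e^{-M_n},k)\le\hat N_n(E,k)\le N_n(E,k),\label{trunc}\\
D(E-2\epsilon_n)\le\hat D_n(E)\le D(E+2\epsilon_n).\label{truncD}
\end{gather}
\end{Lem}

\begin{proof}
For $|b|>r\ge M_n^2$ we have $\bigl||k+b|^2-z\bigr|\ge2C_1$. Hence $\|\Pi_ru\|\le\frac12\|\Pi_{r-L_n}u\|$, and iteration gives the first assertion. There are at most $L_n^C$ eigenvalues of $H^{(n)}(k)$ below $M_n^3$. After restriction to $|b|\le M_n^3$, their eigenvectors are orthonormal eigenvectors of $\hat H_n(k)$ up to errors $Ce^{-2M_n}$. The minimax principle gives \eqref{trunc}, and \eqref{truncD} follows.
\end{proof}

\subsection{Semi-algebraic Sets.}
A subset of $\R^m$ has \emph{complexity} at most $B$, $B\ge2$, if it is a Boolean combination of sets $\{p\ge0\}$, involving at most $B$ real polynomials $p$ of degree at most $B$. The complexity of a function is that of its graph. In all our applications the number of variables, including the quantified ones, is bounded in terms of $d$. We use two results from \cite[Chapters 11 and 14]{BPR}.
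\begin{itemize}
\item A set defined by a first-order formula involving at most $B$ polynomials of degree at most $B$ has complexity at most $B^C$.
\item For such a family of polynomials there is a cylindrical decomposition of $\R^m$ into at most $B^C$ cells, each of complexity at most $B^C$, on which the polynomials have constant signs.
\end{itemize}
In particular, a set of complexity $B$ meets a line in at most $B^C$ intervals and points. A function of complexity $B$ is $C^3$ near almost every point of its domain, and its derivatives up to order three have complexity at most $B^C$. On a line it has at most $B^C$ intervals of monotonicity.

\begin{Lem}\label{L:sa}
Let $X\subset[-B,B]^m$ and $u:X\to\R$ have complexity at most $B$.
\begin{enumerate}
\item $\bigl|\{|u|\le a,\ |\partial_iu|\ge a'\}\bigr|\le B^Ca/a'$ for all $a,a'>0$.
\item If $|X|>B^Cr$, then $X$ contains a cube of side $r$.
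\end{enumerate}
\end{Lem}

\begin{proof}
In Part 1 we may restrict ourselves to points near which $u$ is $C^1$. A line in the direction $e_i$ then meets the set in at most $B^C$ intervals, each of length at most $2a/a'$. For Part 2, put $X_0=X$ and $X_i=\{x:x+[0,r]e_i\subset X_{i-1}\}$. These sets have complexity at most $B^C$, so $|X_{i-1}\setminus X_i|\le B^Cr$. Any point of $X_m$ is a vertex of the required cube.
\end{proof}

The functions $\lambda_j$, $\hat N_n(E,\cdot)$ and the entries of $P_j$ have complexity at most $L_n^C$. Indeed, by Descartes' rule, the number of eigenvalues below $E$ is determined by the signs of the coefficients of $\det(\hat H_n-E-z)$ as a polynomial in $z$. If $\lambda_j$ has multiplicity $m$, then
$$P_j=m\,\partial_z^{m-1}\operatorname{adj}(z-\hat H_n)\big/\partial_z^m\det(z-\hat H_n)\quad\text{at }z=\lambda_j.$$
The same bound holds for linear combinations of the entries of $P_j$. It remains valid if $\Re v_b$ or $\Im v_b$, for one $b$, is treated as an additional variable.

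\subsection{The First Approximation.}\label{S:first}
Let $\rho$ be large, and let $n_0$ be the largest index with $L_{n_0}\le\rho^\sigma$. Write $L=L_{n_0}$ and $R=\rho^{2\sigma}$. By \eqref{L},
\begin{equation}\label{n0}
\rho\le M_{n_0},\qquad\epsilon_{n_0}\le\rho^{-\sigma A/2}.
\end{equation}
Divide $K_{n_0}$ into congruent parallelepipeds $Q$, similar to $K$, with diameter of order $\rho^{-2}$. Fix one of them and a point $k_Q\in Q$. Let
$$S=\bigl\{b\in L^{-1}\Gamma^\dagger:\ \bigl||k_Q+b|^2-\rho^2\bigr|\le2C_1+3\bigr\}.$$
Join two points of $S$ if the distance between them is at most $3R$. The connected components of the resulting graph are called \emph{clusters}.

\begin{Lem}[Geometric Lemma]\label{L:geom}
Every cluster has diameter at most $R^{C_2}$, where $C_2=C_2(d)$.
\end{Lem}

\begin{proof}
In this proof the exponents depend only on $d$. Let $\xi_0,\dots,\xi_m$, $m\geq1$, be distinct points of $k_Q+S$ with $|\xi_{i+1}-\xi_i|\le3R$. For an integer $p\ge1$ let $F(i,p)$ be the span of the vectors $\xi_j-\xi_i$, $|j-i|\le p$. These vectors have length at most $3Rp$, and $|\langle\xi_i,\xi_j-\xi_i\rangle|\le C(Rp)^2$. A basis of $F(i,p)$ chosen among them has Gram determinant at least $cL^{-2d}$. By Cramer's rule, the projection of $\xi_i$ onto $F(i,p)$ has length at most $(Rp)^C$.

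Suppose that $F(j,p)$ is the same space $F$ for all $j$ in an interval of indices. Then the corresponding $\xi_j$ lie in one translate of $F$, at mutual distances at most $2(Rp)^C$. So the interval contains at most $(Rp)^{C'}$ indices, with an integer $C'=C'(d)$.

Put $p_0=1$ and $p_{l+1}=p_l+\lceil Rp_l\rceil^{C'}$, and assume that $m\ge p_d$. For any $i$, the spaces $F(j,p_l)$ with $|j-i|\le p_{l+1}-p_l$ lie in $F(i,p_{l+1})$. By the previous paragraph, one of them has smaller dimension than $F(i,p_{l+1})$. After $d$ steps we find $j$ with $F(j,1)=\{0\}$, which is impossible. Thus $m<p_d\le R^C$.
\end{proof}

We fix $\sigma$ so small that $R^{C_2+2d+2}\le\rho^{1/10}$. For a cluster $\mathcal C$, let $\mathcal C^+$ be the set of lattice points at distance at most $R$ from $\mathcal C$. These sets are disjoint. Let $\tilde H(k)$ be obtained from $H^{(n_0)}(k)$ by deleting all matrix elements that connect a set $\mathcal C^+$ with its complement. Let $\tilde N(E,k)$ be its counting function.

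Choose $\xi_{\mathcal C}\in k_Q+\mathcal C$. For $k\in Q$ and $b\in\mathcal C^+$ we have $|k+b-\xi_{\mathcal C}|\le\rho^{1/10}$. Hence each eigenvalue $\mu(k)$ of the block $\mathcal C^+$ satisfies
\begin{equation}\label{mono}
|\mu(k)-\mu(k')-2\langle\xi_{\mathcal C},k-k'\rangle|\le2\rho^{1/10}|k-k'|,\qquad k,k'\in Q.
\end{equation}

\begin{Lem}\label{L:first}
Let $\zeta=2^{-\rho^\sigma/2}$. For $k\in Q$ and $|E-\rho^2|\le1/2$,
\begin{equation}\label{block}
\tilde N(E-\zeta,k)\le N_{n_0}(E,k)\le\tilde N(E+\zeta,k).
\end{equation}
The block of $\tilde H(k)$ outside all the sets $\mathcal C^+$ has no eigenvalues in $[\rho^2-1,\rho^2+1]$. If $[E-\eta,E+\eta]$ lies in this interval, then
\begin{equation}\label{blockW}
\sum_Q\int_Q\bigl(\tilde N(E+\eta,k)-\tilde N(E-\eta,k)\bigr)dk\le C\rho^{d+1}\eta.
\end{equation}
\end{Lem}

\begin{proof}
Let $|E-\rho^2|\le1$. For $b\notin S$ we have $\bigl||k+b|^2-E\bigr|\ge2C_1$. The off-diagonal parts of $H^{(n_0)}$ and $\tilde H$ have norms at most $C_1$. So the restrictions of $H^{(n_0)}-E$ and $\tilde H-E$ to any subset of $S^c$ are inverted by Neumann series with ratio $1/2$. They have as many negative eigenvalues as their common diagonal part, and this number does not depend on $E$ or $k$.

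Let $\mathcal S(E)$ and $\tilde{\mathcal S}(E)$ be the Schur complements of the two operators on $S$. In their Neumann series, a term with at most $R/L$ factors of the potential involves only paths that stay inside one set $\mathcal C^+$. Such terms are the same for both operators. Since $R/L\ge\rho^\sigma$, we get $\|\mathcal S-\tilde{\mathcal S}\|\le\zeta$. Also $d\tilde{\mathcal S}/dE\le-1$. Hence $\tilde{\mathcal S}(E+\zeta)\le\mathcal S(E)\le\tilde{\mathcal S}(E-\zeta)$ for $|E-\rho^2|\le1/2$, and Sylvester's law of inertia gives \eqref{block}.

By \eqref{mono}, $\mu$ increases at a rate at least $\rho$ in the direction of $\xi_{\mathcal C}$. Thus $|\mu(k)-E|\le\eta$ on a subset of $Q$ of measure at most $C\rho\eta|Q|$. The blocks $\mathcal C^+$ have at most $C(\rho L)^d$ eigenvalues in total, and $|K_{n_0}|=CL^{-d}$. This gives \eqref{blockW}.
\end{proof}

Taking $\rho^2=E$ and using \eqref{n0}, we obtain the initial estimate.

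\begin{Cor}\label{C:first}
For large $E$ and $0<\eta\le1/4$,
$$\omega(E,\eta)\le CE^{(d+1)/2}\bigl(\eta+E^{-\sigma A/4}\bigr).$$
\end{Cor}

\subsection{Flat Pieces of Bands.}
The next lemma is the main step of the paper. It involves no randomness.

\begin{Lem}\label{L:flat}
There are $c_*\in(0,1)$ and $C_*\geq1$, depending only on $d$, with the following property. Let $n$ be large, $M\ge M_n^3$, $|E|\le M$ and $k_0\in K_n$. For $|k-k_0|\le1/M$, let $\psi_k$ be an $L_n\Gamma$-periodic trigonometric polynomial with frequencies $|b|\le M$ and $\av|\psi_k|^2=1$. Suppose that $\psi_k(x)$ is $C^3$ in $k$, that its $k$-derivatives of orders $0$ to $3$ are bounded by $M$, and that for all $k$ and $x$
\begin{equation}\label{hyp}
\bigl|(H^{(n)}(k)-E)\psi_k\bigr|\le\delta,\qquad\bigl||\psi_k|^2-|\psi_{k_0}|^2\bigr|\le\delta.
\end{equation}
Then, for every $k'\in K_n$, the operator $H^{(n)}(k')$ has an eigenvalue within distance $M^{C_*}\delta^{c_*}$ of $E$.
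\end{Lem}

\begin{proof}
We may assume that $\delta$ is small. We write $X\lesssim Y$ for $|X|\le M^CY$, where $C=C(d)$. For the trigonometric polynomials below, $\lesssim$ is preserved under differentiation in $x$ and under passing from the mean square norm to the supremum norm.

We use two elementary facts. First, Taylor's formula with the step $a^{1/3}/M$ shows that
\begin{equation}\label{LK}
f'(0)\lesssim a^{2/3},\quad f''(0)\lesssim a^{1/3},\qquad\text{if }|f|\le a\le1\text{ and }f'''\lesssim1\text{ on }[-1/M,1/M].
\end{equation}
Second, if $F$ is a smooth periodic vector function with $\Delta F\lesssim1$, then
\begin{equation}\label{small}
\av\bigl(|\nabla F|^2\,\mathbf 1_{\{|F|\le2\tau\}}\bigr)\lesssim\tau.
\end{equation}
To see this, multiply the Laplacian of each real component of $F$ by the truncation of that component at the levels $\pm2\tau$, and integrate by parts.

Fix a smooth function $\chi_0:[0,\infty)\to[0,1]$ which is $0$ on $[0,1]$ and $1$ on $[4,\infty)$. Fix a coordinate vector $e$. A dot denotes the derivative along $k=k_0+te$ at $t=0$, and we omit the index $k_0$.

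\emph{Step 1. The Wronskian $J=\psi\nabla\dot\psi-\dot\psi\nabla\psi+ie\psi^2$ is small.}
Put $q_k=|\psi_k|^2$ and $Y_k=(H^{(n)}(k)-E)\psi_k$. By \eqref{hyp} and \eqref{LK},
\begin{equation}\label{dots}
\dot q,\ \ddot q,\ Y,\ \dot Y,\ \ddot Y\lesssim\delta^{1/3},
\end{equation}
and the same holds for their $x$-derivatives. Let $\delta^{1/2}\le\tau\le1/4$. At a point where $|\psi|\le2\tau$ we have $|\psi_k|\le3\tau$ for all $k$. Therefore
\begin{equation}\label{near0}
\dot\psi\lesssim\tau^{2/3},\qquad\ddot\psi\lesssim\tau^{1/3}\qquad\text{on }\{|\psi|\le2\tau\}.
\end{equation}
Where $\psi_k\neq0$, write $\nabla\psi_k/\psi_k+ik=p_k+iu_k$ with real vectors $p_k=\nabla q_k/(2q_k)$ and $u_k$. The real and imaginary parts of $Y_k/\psi_k$ give
\begin{equation}\label{polar}
|u_k|^2=E-V^{(n)}+\div p_k+|p_k|^2+\Re(Y_k/\psi_k),\qquad\div(q_ku_k)=-\Im(\bar\psi_kY_k).
\end{equation}
We have $\ddot u=\nabla\beta$, where $\beta=\Im(\ddot\psi/\psi-\dot\psi^2/\psi^2)$ is periodic. Differentiate the first equation in \eqref{polar} twice in $t$. Each resulting term on the right contains a factor from \eqref{dots} or an $x$-derivative of one. Hence
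$$|\dot u|^2+\langle u,\nabla\beta\rangle\lesssim\delta^{1/3}\tau^{-C}\qquad\text{on }\{|\psi|\ge\tau\}.$$
Multiply this by $\chi q$, where $\chi=\chi_0(q/\tau^2)$. Integrating by parts and using the second equation in \eqref{polar}, we get
$$\av(\chi q|\dot u|^2)\lesssim\av\bigl(|\beta|\,|qu|\,|\nabla\chi|\bigr)+\delta^{1/3}\tau^{-C}.$$
On the support of $\nabla\chi$ we have $\tau\le|\psi|\le2\tau$. There $\beta\lesssim\tau^{-2/3}$ by \eqref{near0}, and $|qu|\,|\nabla\chi|\lesssim|\nabla\psi|^2+\tau$. By \eqref{small}, the first term on the right is $\lesssim\tau^{1/3}$.

On $\{|\psi|\ge2\tau\}$ we have $J=\psi^2(\dot p+i\dot u)$, with $\dot p\lesssim\delta^{1/3}\tau^{-C}$. On the complement, $J\lesssim\tau^{2/3}$ by \eqref{near0}. Thus $\av|J|^2\lesssim\tau^{1/3}+\delta^{1/3}\tau^{-C}$. Choose $\tau$ to be a small power of $\delta$. We conclude that $J$ and its derivatives are $\lesssim\delta_1$, where $\delta_1=\delta^c$.

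\emph{Step 2. Construction of an almost locally constant phase.}
Let $\phi=-i\dot\psi+\langle e,x\rangle\psi$. Then $\phi(x+\gamma)=\phi(x)+\langle e,\gamma\rangle\psi(x)$ for $\gamma\in L_n\Gamma$, and $\psi\nabla\phi-\phi\nabla\psi=-iJ$. For multi-indices $I,I'$ put
$$[I,I']=\partial^I\psi\,\partial^{I'}\phi-\partial^{I'}\psi\,\partial^I\phi.$$
These functions are periodic. They and their derivatives are $\lesssim1$. We write $0$, $j$, $ij$ for the multi-indices of $1$, $\partial_j$, $\partial_i\partial_j$.

We know that $[0,j]\lesssim\delta_1$, together with derivatives. The symmetric and antisymmetric parts of $\partial_i[0,j]=[0,ij]+[i,j]$ show that the same is true for $[0,ij]$ and $[i,j]$. For $Z=[l,ij]$ we have the identities
$$\psi Z=\partial_l\psi\,[0,ij]-\partial_i\partial_j\psi\,[0,l],\qquad Z^2\nabla\psi=Z\nabla(\psi Z)-\psi Z\,\nabla Z.$$
So $|F|\,|Z|^2\lesssim\delta_1$, where $F=(\psi,\nabla\psi)$.

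Now let $\tau=\delta_1^{1/8}$, and work on the set $\{|F|\ge\tau\}$. There $[I,I']\lesssim(\delta_1/\tau)^{1/2}$ for all $|I|\le1$, $|I'|\le2$. Put $G=(\phi,\nabla\phi)$ and $z=\langle G,F\rangle/|F|^2$, the product being linear in the first argument. Then
$$\partial^{I'}\phi-z\,\partial^{I'}\psi=|F|^{-2}\sum_{|I|\le1}\overline{\partial^I\psi}\,[I,I']\lesssim\delta_1^{1/2}\tau^{-3/2},\qquad|I'|\le2.$$
Differentiating $\langle G-zF,F\rangle=0$, we obtain
$$|F|^2\partial_iz=\langle\partial_iG-z\partial_iF,F\rangle+\langle G-zF,\partial_iF\rangle.$$
Hence $\nabla z\lesssim\delta_1^{1/2}\tau^{-7/2}=\tau^{1/2}$. Moreover, $z-\langle e,x\rangle$ is periodic.

Carry out Steps 1 and 2 for each coordinate vector, and collect the functions $\Re z$. We obtain a smooth $\R^d$-valued function $\vartheta$ on $\{F\ne0\}$ such that
$$\vartheta(x)-x\ \text{ is periodic},\qquad\nabla\vartheta\lesssim\tau^{1/2}\ \text{ on }\{|F|\ge\tau\}.$$

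\emph{Step 3. Approximate Bloch functions for all quasimomenta.}
Put
$$\Psi=e^{i\langle k_0,x\rangle}\psi,\qquad f=\chi_0(|F|^2/\tau^2)\,e^{i\langle k'-k_0,\vartheta\rangle}.$$
The function $f\Psi$ is smooth and has quasimomentum $k'$. Also $\av|f\Psi|^2\ge1-4\tau^2\ge1/2$. We have
$$|F|\,|\nabla f|\lesssim\tau^{1/2}+|\nabla F|\,\mathbf 1_{\{|F|\le2\tau\}},$$
so $\av(|F|^2|\nabla f|^2)\lesssim\tau$ by \eqref{small}. Next,
$$(H^{(n)}-E)(f\Psi)=fe^{i\langle k_0,x\rangle}Y-\div(\Psi\nabla f)-\nabla f\cdot\nabla\Psi.$$
Since $|\Psi|+|\nabla\Psi|\lesssim|F|$, the norm of this function in the Sobolev space of order $-1$ on the cell is $\lesssim\tau^{1/2}$. By the spectral theorem, $H^{(n)}(k')$ has an eigenvalue $\mu$ with $|\mu-E|^2\lesssim\tau(\mu+C_1+1)$. It follows that $\mu-E\lesssim\tau^{1/2}$.
\end{proof}

\subsection{Next Steps of Approximation.}
Let $w=(w_a)$ be the list of the numbers $\Re v_b$, $\Im v_b$ for $b\in\Theta_n\setminus\{0\}$, one $b$ from each pair $\pm b$. Then $V^{(n)}=\sum_aw_aU_a$, where $U_a$ is $2\cos\langle b,x\rangle$ or $-2\sin\langle b,x\rangle$. Put
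$$g_{j,a}(k)=\tr(P_jU_a)/\tr P_j.$$
Outside a proper algebraic subset of the space of pairs $(k,w)$, the number of distinct eigenvalues of $\hat H_n$ is maximal, and $\lambda_j$, $P_j$ are analytic. At such points, differentiation of $\hat H_nP_j=\lambda_jP_j$ gives $P_jU_aP_j=(\partial\lambda_j/\partial w_a)P_j$. Therefore
\begin{equation}\label{HF}
g_{j,a}=\partial\lambda_j/\partial w_a=\av(U_a|\psi|^2)\quad\text{for every unit vector }\psi\in\operatorname{Ran}P_j.
\end{equation}
We introduce the parameters
$$s_n=L_n^{-(1+\theta/2)A},\qquad\delta_n=L_n^{-\theta A/4},\qquad\eta_n=L_n^{-(1+3\theta/4)A}.$$
For large $A$ and $n$ we have $2\epsilon_n\le\eta_n$ and $\epsilon_{n-1}\le\delta_n$. Let $\mathcal E_n$ be the set of $k\in K_n$ such that, for some $i,j,a$,
$$|\partial_{k_i}\lambda_j(k)|\le s_n\quad\text{and}\quad|\partial_{k_i}g_{j,a}(k)|\ge\delta_n.$$

\begin{Def}
The step $n$ is \emph{regular} if \eqref{HF} holds for almost every $k$ and $|\mathcal E_n|\le L_n^{-\theta A/5}$.
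\end{Def}

This condition does not involve the energy.

\begin{Lem}\label{L:prob}
Let $V$ be random, $0<\kappa\le1$, and let $n$ be large. For the potential $\kappa V$, the step $n$ fails to be regular with probability at most $\kappa^{-1}L_n^{-\theta A/25}$.
\end{Lem}

\begin{proof}
The first requirement holds almost surely, by Fubini's theorem. Fix $i,j,a,k$ and all the coefficients except $w_a$. The derivative of $\partial_{k_i}\lambda_j$ with respect to $w_a$ is $\partial_{k_i}g_{j,a}$. By Lemma \ref{L:sa}(1), the two inequalities defining $\mathcal E_n$ hold on a set of $w_a$ of measure at most $L_n^Cs_n/\delta_n$. The density of $w_a$ is at most $\kappa^{-1}C_0L_n^{A+1}$. Summing over $i,j,a$ and integrating in $k$, we get $\mathbb E|\mathcal E_n|\le\kappa^{-1}L_n^{C-\theta A/4}$. It remains to apply Markov's inequality.
\end{proof}

Put $c_1=c_*\theta/10$ and $c_2=c_1/(28C_*)$.

\begin{Lem}\label{L:step}
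Let $n$ be large and regular, and let $|E|\le L_n$. Then
\begin{equation}\label{step}
\omega(E,L_n^{-c_1A})\le L_n^{-d-1}\quad\Longrightarrow\quad\omega(E,L_n^{-2A})\le L_n^{-c_2A}.
\end{equation}
\end{Lem}

\begin{proof}
Put $r=L_n^{-c_2A}$. As $A$ is large, each factor $L_n^C$ below is at most $r^{-1}$. Suppose that the conclusion fails. Then $\omega(E,\eta_n)>r$, and by \eqref{truncD}
$$\sum_j\bigl|\{k\in K_n:|\lambda_j(k)-E|\le2\eta_n\}\bigr|\ge r.$$
Remove from these sets the points where $|\partial_{k_i}\lambda_j|>s_n$ for some $i$. By Lemma \ref{L:sa}(1), their measure is at most $L_n^C\eta_n/s_n=L_n^{C-\theta A/4}$. Remove also $\mathcal E_n$. Since $c_2\le\theta/10$, the remaining sets still have total measure at least $r/2$.

Let $\mathbf e_b$ be the canonical basis vectors. By the pigeonhole principle, there are $j$ and $b_*$ such that the set $X$ of $k\in K_n$ with
$$|\lambda_j-E|\le2\eta_n,\qquad|\partial_{k_i}g_{j,a}|<\delta_n\ \text{ for all }i,a,\qquad P_j\mathbf e_{b_*}\ne0$$
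has measure at least $r^2$. On $X$ put $\psi_k=P_j\mathbf e_{b_*}/\|P_j\mathbf e_{b_*}\|$. The set $X$ and the Fourier coefficients of $\psi_k$ have complexity at most $L_n^C$, and the coefficients are bounded by $1$.

Apply Lemma \ref{L:sa}(1) successively to these coefficients and their first and second derivatives. Outside a set of measure $L_n^Cr^4$, their derivatives of order $l\le3$ are bounded by $r^{-4l}$. We also discard the points near which these coefficients or the functions $g_{j,a}$ are not $C^3$. What remains of $X$ has complexity at most $L_n^C$ and measure at least $r^2/2$. By Lemma \ref{L:sa}(2), it contains a cube of side $r^4$. Let $k_0$ be its center.

We check \eqref{hyp} on this cube with $\delta=L_n^{-\theta A/5}$. By Lemma \ref{L:trunc},
$$|(H^{(n)}(k)-E)\psi_k|\le L_n^C(\eta_n+e^{-2M_n})\le\delta.$$
By continuity, $g_{j,a}(k)=\av(U_a|\psi_k|^2)$ on the whole cube. Hence the Fourier coefficients of $|\psi_k|^2-|\psi_{k_0}|^2$ with indices in $\Theta_n$ are at most $C\delta_n$. To estimate the others, split $V^{(n)}$ into $V^{(n-1)}$ and a remainder of norm at most $\epsilon_{n-1}$. Since $\lambda_j\le L_n+1$, the eigenvalue equation gives
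$$\|\Pi_t\psi_k\|\le\tfrac12\|\Pi_{t-L_{n-1}}\psi_k\|+\epsilon_{n-1},\qquad t\ge L_n/4.$$
Iterating and using \eqref{L}, we get $\|\Pi_{L_n/2}\psi_k\|\le3\epsilon_{n-1}$. So the Fourier coefficients of $|\psi_k|^2$ outside $\Theta_n$ are at most $6\epsilon_{n-1}$. Altogether, $\bigl||\psi_k|^2-|\psi_{k_0}|^2\bigr|\le L_n^C\delta_n\le\delta$.

Apply Lemma \ref{L:flat} with $M=r^{-14}$. For every $k'\in K_n$, the operator $H^{(n)}(k')$ has an eigenvalue whose distance from $E$ is at most
$$M^{C_*}\delta^{c_*}=L_n^{c_1A/2-2c_1A}.$$
Consequently $\omega(E,L_n^{-c_1A})\ge(2\pi)^{-d}|K_n|>L_n^{-d-1}$. This contradicts the hypothesis of \eqref{step}.
\end{proof}

\begin{Thm}\label{T:Holder}
There is $\alpha=\alpha(d,\theta)>0$ such that the following holds for large $A$. Suppose that $n_1$ is large and that all steps $n\ge n_1$ are regular. Then
\begin{equation}\label{Holder}
\omega(E,\eta)\le E^d\eta^\alpha,\qquad E\ge L_{n_1},\quad0<\eta\le1/4.
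\end{equation}
If, in addition, $\|V\|_\infty\le C_1L_{n_1-1}^{-\theta A/50}$, then $D$ is H\"older continuous with exponent $\alpha$ on every bounded interval.
\end{Thm}

\begin{proof}
We prove by induction on $n\ge n_1$ that
\begin{equation}\label{ind}
\omega(E,L_n^{-2A})\le L_n^{-c_2A}
\end{equation}
for $L_{n_1}\le E\le L_n$, and for all $|E|\le L_n$ under the additional assumption. It suffices to verify the hypothesis of \eqref{step}. Let $m$ be the largest index with $L_m\le L_n^{c_1/2}$. Then $m<n$ and $L_m\ge L_n^{\theta c_1/2}$. If $E<-L_m$, then $\omega(E,L_n^{-c_1A})=0$. Three cases remain.

If $E>L_m$, Corollary \ref{C:first} gives $\omega(E,L_n^{-c_1A})\le L_n^{C-cA}$.

If $|E|\le L_m$ and $m\ge n_1$, the induction hypothesis gives
$$\omega(E,L_n^{-c_1A})\le\omega(E,L_m^{-2A})\le L_m^{-c_2A}\le L_n^{-cA}.$$

The case $|E|\le L_m$, $m<n_1$ occurs only under the additional assumption. Then $\|V\|_\infty\le C_1L_n^{-cA}$. Comparison with the free operator gives $\omega(E,L_n^{-c_1A})\le L_n^{C-cA}$.

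In each case the bound is at most $L_n^{-d-1}$ for large $A$. This proves \eqref{ind}.

Put $\alpha=\min(c_2\theta/2,\sigma\theta/8)$. Let $n\ge n_1$ be the first index with $L_n\ge|E|$. If $\eta\le L_n^{-2A}$, apply \eqref{ind} with the largest $n'\geq n$ for which $\eta\le L_{n'}^{-2A}$. Then $\eta>L_{n'}^{-2A/\theta}$, so $\omega(E,\eta)\le\eta^\alpha$. This proves the second assertion, and \eqref{Holder} for these $\eta$. If $E\ge L_{n_1}$ and $\eta>L_n^{-2A}$, then $\eta>E^{-2A/\theta}$. So $E^{-\sigma A/4}\le\eta^\alpha$, and \eqref{Holder} follows from Corollary \ref{C:first}.
\end{proof}

\section{Isoenergetic Surfaces and the Bethe--Sommerfeld Property.}

\subsection{A Signed Area.}
Write $k=(y,t)\in\R^{d-1}\times\R$. Let $\varphi(p,T)$ be a function of a vector $p\in\R^{d-1}$ and a symmetric matrix $T$. We assume that $0\le\varphi\le1$, that $\varphi(p,0)=0$, and that $\varphi$ has Lipschitz constant at most $B$. Let $\mathcal F_B$ be the class of functions $g:\R^d\to\Z$ with $|g|\le B$, supported in $[-B,B]^d$, whose level sets have complexity at most $B$.

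For $g\in\mathcal F_B$, take a cylindrical decomposition adapted to the level sets. Over each open cell of $\R^{d-1}$ there are functions $t_1(y)<\dots<t_m(y)$ such that $g$ equals a constant $g_i$ between the graphs of $t_i$ and $t_{i+1}$. Below the first graph and above the last one, $g$ has the values $g_0=g_m=0$. Define
\begin{equation}\label{Phi}
\Phi(g)=\sum_{\text{cells}}\int\sum_{i=1}^m(g_{i-1}-g_i)\,\varphi(\nabla t_i,\nabla^2t_i)\,dy.
\end{equation}
Only graphs across which $g$ jumps contribute. Passing to common refinements, we see that $\Phi$ does not depend on the decomposition and is additive in $g$. It is invariant under translations. Jumps across hyperplanes contribute nothing, because $\varphi(p,0)=0$.

\begin{Lem}\label{L:Phi}
If $g\in\mathcal F_B$ and $\|g\|_{L_1}\le\mu\le1$, then $|\Phi(g)|\le B^C\mu^{1/6}$.
\end{Lem}

\begin{proof}
Write $\varphi_i=\varphi(\nabla t_i,\nabla^2t_i)$. The sum over $i$ in \eqref{Phi} equals $\sum_{i=1}^{m-1}g_i(\varphi_{i+1}-\varphi_i)$. If $g_i\ne0$, then $u=t_{i+1}-t_i$ is positive and its integral over the cell is at most $\mu$. So $u\le\mu^{1/2}$ outside a set of measure $\mu^{1/2}$. Apply Lemma \ref{L:sa}(1) twice. Outside a set of measure $B^C\mu^{1/6}$, the first derivatives of $u$ are at most $\mu^{1/3}$ and the second ones are at most $\mu^{1/6}$. There $|\varphi_{i+1}-\varphi_i|\le CB\mu^{1/6}$. Sum over $i$ and over the cells.
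\end{proof}

\subsection{The Area in the First Approximation.}
We return to the notation of Section \ref{S:first}. For a unit vector $\nu$ put
$$\ell(\nu)=\min\bigl\{|\langle\nu,b\rangle|:\ b\in L^{-1}\Gamma^\dagger,\ 0<|b|\le3R\bigr\}.$$
The set of $\nu$ with $\ell(\nu)<3\rho^{-1/10}$ has measure at most $CR^{2d+1}\rho^{-1/10}$, which tends to zero as $\rho\to\infty$. Let $\nu(p)=(-p,1)/\sqrt{1+|p|^2}$ be the normal to a graph with gradient $p$. Write $\lfloor s\rceil=\min(1,\max(0,s))$, and choose
$$\varphi(p,T)=\bigl\lfloor2-2|p|\bigr\rceil\,\bigl\lfloor\rho^{1/10}\ell(\nu(p))-1\bigr\rceil\,\bigl\lfloor-2\rho\tr T\bigr\rceil.$$
The Lipschitz constant of $\varphi$ is at most $C\rho$. We use this same function at all steps $n\ge n_0$, and put
$$\Phi_n(E)=\Phi\bigl(\hat N_n(E,\cdot)\mathbf 1_{K_n}\bigr).$$

\begin{Lem}\label{L:area}
For large $\rho$ and $|E-\rho^2|\le1/4$ we have $\Phi_{n_0}(E)\ge c\rho^{d-1}$, where $c=c(d)>0$.
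\end{Lem}

\begin{proof}
By \eqref{trunc}, \eqref{block} and \eqref{blockW}, the $L_1(Q)$-norm of $\hat N_{n_0}-\tilde N$ is at most $C\rho^{d+1}\zeta$. By Lemma \ref{L:Phi}, $\Phi_{n_0}(E)$ differs from $\sum_Q\Phi(\tilde N\mathbf 1_Q)$ by at most $\rho^C\zeta^{1/6}\le1$. By additivity, the latter sum equals the sum of the terms $\Phi(\mathbf 1_{\{\mu<E\}}\mathbf 1_Q)$ over all $Q$ and all eigenvalues $\mu$ of the blocks $\mathcal C^+$.

Suppose that a piece of the surface $\{\mu=E\}$ contributes at a point with normal $\nu$. Then $\ell(\nu)>\rho^{-1/10}$. Applying \eqref{mono} along the surface, we find that $\xi_{\mathcal C}=\pm\rho\nu+O(\rho^{1/10})$. Hence $\xi=\xi_{\mathcal C}$ satisfies
\begin{equation}\label{nonres}
\bigl||\xi+b|^2-|\xi|^2\bigr|\ge\rho^{9/10},\qquad b\in L^{-1}\Gamma^\dagger,\quad0<|b|\le3R.
\end{equation}
So the cluster consists of one point $b_0$. The block is then $H_\circ(k+b_0)$, where $H_\circ(\xi)$ is the restriction of the matrix $H^{(n_0)}(\xi)$ to $|b|\le R$.

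Consider the complex ball of radius $\rho^{3/4}$ around any point obeying \eqref{nonres}. In this ball the diagonal entry $\xi^2=\sum\xi_i^2$ of $H_\circ(\xi)$ is at distance at least $\rho^{9/10}/2$ from the other diagonal entries. So $H_\circ(\xi)$ has exactly one eigenvalue $\mu_\circ(\xi)$ with $|\mu_\circ-\xi^2|\le C_1$. It is holomorphic, and the other eigenvalues are at distance at least $\rho^{9/10}/3$ from it. By Cauchy's estimates, in the ball of half the radius,
$$\nabla\mu_\circ=2\xi+O(\rho^{-3/4}),\qquad\nabla^2\mu_\circ=2I+O(\rho^{-3/2}).$$
Write the surface $\{\mu_\circ=E\}$ as a graph $t=t(y)$ with $|\nabla t|\le1$. Implicit differentiation gives
$$\rho\tr\nabla^2t=-\frac{\rho}{\xi_d}\bigl(d-1+|\nabla t|^2\bigr)+o(1).$$
If $\xi_d<0$, the last factor of $\varphi$ vanishes. If $\xi_d>0$, it equals $1$, and the jump $g_{i-1}-g_i$ is $+1$. Thus every contribution is nonnegative.

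Now let $|y|\le\rho/4$, put $\xi^0=(y,\sqrt{\rho^2-|y|^2})$, and suppose that $\ell(\xi^0/\rho)\ge3\rho^{-1/10}$. The set of such $y$ has measure at least $c(d)\rho^{d-1}$. The point $\xi^0$ obeys \eqref{nonres}. So there is $\xi=\xi^0+O(\rho^{-1})e_d$ with $\mu_\circ(\xi)=E$, and $\varphi=1$ at this point of the surface. Write $\xi=k+b_0$ with $k\in K_{n_0}$, and let $Q$ contain $k$. Then $b_0$ belongs to the corresponding set $S$ and forms a cluster by itself. All these points therefore contribute to the sum, each with weight one.
\end{proof}

\subsection{Proof of the Bethe--Sommerfeld Property.}

\begin{Thm}\label{T:BS}
Let $0<\alpha\le1$, and let $A$ be large in terms of $d,\theta,\alpha$. Suppose that $V$ obeys \eqref{V} and that \eqref{Holder} holds for all large $E$. Then the lower bound in \eqref{IDS} holds for all large $\lambda$. In particular, the spectrum of $H$ contains a semiaxis.
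\end{Thm}

\begin{proof}
Put $\rho^2=\lambda$. Let $\lambda\le E\le\lambda+1/4$ and $n\ge n_0$. By additivity and translation invariance, $\Phi_{n+1}(E)-\Phi_n(E)=\Phi(g)$, where
$$g(k)=\Bigl(\hat N_{n+1}(E,k)-\sum_{b\in P_{n,n+1}}\hat N_n(E,k+b)\Bigr)\mathbf 1_{K_{n+1}}(k).$$
By \eqref{fold} and \eqref{trunc}, both terms in the bracket lie between the two sums $\sum_bN_n(E\pm2\epsilon_n,k+b)$. Hence
$$\|g\|_{L_1}\le(2\pi)^d\omega(E,3\epsilon_n)\le L_n^C\epsilon_n^\alpha,$$
since $\rho\le M_n$. Also $g\in\mathcal F_B$ with $B=L_n^C$. Lemma \ref{L:Phi} gives
$$|\Phi_{n+1}(E)-\Phi_n(E)|\le L_n^C\epsilon_n^{\alpha/6}\le L_n^{-1}.$$
Together with Lemma \ref{L:area}, this shows that $\Phi_n(E)\ge c\rho^{d-1}$ for all $n\ge n_0$.

The boundary of $K_n$ contributes nothing to $\Phi_n$. Therefore
$$\Phi_n(E)\le\sum_j\int\#\{t:\ (y,t)\in K_n,\ \lambda_j(y,t)=E\}\,dy.$$
Integrate over $\lambda\le E<\lambda+\eta$ and use the one-dimensional area formula. At these energies $|\nabla\lambda_j|\le2(\lambda_j+C_1)^{1/2}\le3\rho$. Thus
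$$c\rho^{d-1}\eta\le\sum_j\int_{K_n}|\partial_t\lambda_j|\,\mathbf 1_{\{\lambda\le\lambda_j<\lambda+\eta\}}\,dk\le3\rho\,(2\pi)^d\bigl(\hat D_n(\lambda+\eta)-\hat D_n(\lambda)\bigr).$$
Let $n\to\infty$, using \eqref{truncD} and the continuity of $D$. This gives the lower bound. Since $D$ is constant on gaps, there are no gaps at high energies.
\end{proof}

\section{Absolute Continuity of the Spectrum.}

\subsection{Convergence of Spectral Densities.}

\begin{Thm}\label{T:ac}
Let $0<\alpha\le1$, and let $A$ be large in terms of $d,\theta,\alpha$. Suppose that $V$ obeys \eqref{V} and that $D$ is H\"older continuous with exponent $\alpha$ on a bounded open interval $I_0$. Then the spectrum of $H$ is purely absolutely continuous in $I_0$.
\end{Thm}

\begin{proof}
Let $f$ be a function whose Fourier transform $\hat f$ is the indicator function of a cube. Such functions span a dense subspace. So it suffices to show that the spectral measure $\mu$ of $f$ is absolutely continuous in $I_0$. Fix compact intervals $I,I'\subset I_0$ with $I$ in the interior of $I'$. Constants below may depend on $f$, on these intervals and on the H\"older constant.

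Let $f_k=(\hat f(k+b))_{b\in L_n^{-1}\Gamma^\dagger}$. Let $\mu_n$ be the integral over $k\in K_n$ of the spectral measures of $f_k$ for $\hat H_n(k)$. That is,
$$\int\phi\,d\mu_n=\sum_j\int_{K_n}\phi(\lambda_j(k))\,a_j(k)\,dk,\qquad a_j=\|P_jf_k\|^2/\tr P_j.$$
The functions $a_j$ are bounded by $L_n^C$ and have complexity at most $L_n^C$.

Let $\mathcal P_y$ be the Poisson kernel, and put $y_n=\epsilon_n^{1/3}$. Apply the resolvent identity to $H$ and $H^{(n)}$, and Lemma \ref{L:trunc} to $u=(\hat H_n(k)-E-iy)^{-1}f_k$. This gives
\begin{equation}\label{res}
|\mathcal P_y*(\mu-\mu_n)|\le C\epsilon_ny^{-2}\le Cy_n\quad\text{on }I,\qquad y_n\le y\le1.
\end{equation}

Put $s=y_{n-1}^{1/4}$ and split $\mu_n=\mu'+\mu''+\mu'''$. Here $\mu'''$ is the restriction of $\mu_n$ to the complement of $I'$, and $\mu''$ comes from the sets
$$X_j=\{k\in K_n:\ \lambda_j(k)\in I',\ |\partial_{k_i}\lambda_j(k)|\le s\ \text{ for all }i\}.$$
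By Lemma \ref{L:sa}(2), $X_j$ contains a cube of side $L_n^{-C}|X_j|$. On this cube $\lambda_j$ varies by at most $Cs$. Since $s\ge\epsilon_n$, \eqref{truncD} and the H\"older condition show that the volume of the cube is at most $Cs^\alpha$. Hence the total mass of $\mu''$ is at most $L_n^Cs^{\alpha/d}$.

Divide the points that contribute to $\mu'$ according to the first index $i$ with $|\partial_{k_i}\lambda_j|>s$. A line in the direction $e_i$ meets the corresponding set in at most $L_n^C$ points and intervals, on each of which $\lambda_j$ and $a_j/|\partial_{k_i}\lambda_j|$ are monotone. The image under $\lambda_j$ of the measure $a_j\,dk_i$ on such an interval has a density which is monotone on its support and bounded by $L_n^C/s$. Integrating over the lines and summing, we find that $\mu'$ has a density $q$ with
$$\|q(\cdot+t)-q\|_{L_1}\le\min\bigl(L_n^C|t|/s,\ 2\|f\|^2\bigr).$$
Therefore $\|\mathcal P_y*q-q\|_{L_1}\le L_n^Cy^{1/2}/s$. Finally, $\mathcal P_y*\mu'''\le Cy$ on $I$.

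Combining these estimates with \eqref{res} for $y=y_{n-1}$ and $y=y_n$, we get
$$\|\mathcal P_{y_n}*\mu-\mathcal P_{y_{n-1}}*\mu\|_{L_1(I)}\le L_n^Cs^{\alpha/d},\qquad s=L_n^{-(A-2d-1)/12}.$$
For large $A$ the right side is summable in $n$. So $\mathcal P_{y_n}*\mu$ converges in $L_1(I)$. It also converges weakly to $\mu$. Hence $\mu$ is absolutely continuous in the interior of $I$.
\end{proof}

\subsection{Proofs of the Main Results.}
Let $\alpha$ be the exponent from Theorem \ref{T:Holder}. It does not depend on $A$. We can therefore choose $A_0=A_0(d,\theta)$ so that Theorems \ref{T:Holder}, \ref{T:BS} and \ref{T:ac} all apply for $A\ge A_0$.

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{L:prob} with $\kappa=1$ and the Borel--Cantelli lemma, almost surely all large steps are regular. Theorem \ref{T:Holder} gives the upper bound in \eqref{IDS}. Theorem \ref{T:BS} gives the lower bound and Part 1. Theorem \ref{T:ac} gives Part 2.
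\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The potential $\kappa V$ obeys \eqref{V} with the same $C_0$. Let $n_1$ be the first index with $L_{n_1}^{\theta A/50}\ge\kappa^{-1}$. It is large when $\kappa$ is small, and $\|\kappa V\|_\infty\le C_1L_{n_1-1}^{-\theta A/50}$. By Lemma \ref{L:prob}, all steps $n\ge n_1$ are regular outside an event of probability at most $2\kappa^{-1}L_{n_1}^{-\theta A/25}\le2\kappa$. It remains to apply the second assertion of Theorem \ref{T:Holder} and then Theorem \ref{T:ac}.
\end{proof}

\end{document}
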